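# THE FLOATING AREA UNDER LOWER CURVATURE BOUNDS

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove sharp affine isoperimetric inequalities for convex bodies whose Riemannian curvature is bounded from below. On a surface of curvature at least $\lambda\ge0$, the floating area of a convex body is at most that of the disc of equal area in the plane of constant curvature $\lambda$. Blaschke's inequality holds in every product of non-negatively curved surfaces and a Euclidean space. In dimensions three and four, non-negative Ricci curvature alone gives sharp bounds for the total affine mean curvature, attained only by Euclidean ellipsoids. As a consequence, X. Wang's conjecture on the area of a convex boundary holds in dimension four.

*Mathematics Subject Classification.* 52A55 (Primary), 52A40, 53A15, 53C20 (Secondary).

## 1. Introduction

The affine surface area $\Omega(K)$ of a convex body $K\subset\mathbb R^n$ is the integral over its boundary of the Gauss-Kronecker curvature to the power $\frac1{n+1}$. It goes back to W. Blaschke [**8**], as does the affine isoperimetric inequality (see [**18**, Chapter 10])

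$$\Omega(K)\le n\,\kappa_n^{\frac2{n+1}}\operatorname{vol}_n(K)^{\frac{n-1}{n+1}}.\tag{1.1}$$

Here $\kappa_n$ is the volume of the unit ball, and equality characterizes ellipsoids. C. Schütt and E. Werner [**19**] recovered $\Omega$ from the convex floating body. F. Besau and E. Werner [**5**] showed that the same curvature integral governs floating bodies on the sphere, and named it the *floating area*. It has since been studied in other space forms and in projective geometries [**2**, **4**, **6**].

Conjecture 7.5 of [**5**] states that caps maximize the floating area among spherical convex bodies of given volume. B. Basit, S. Hoehner, Z. Lángi and J. Ledford [**3**] verified this for smooth symmetric bodies on $\mathbb S^2$. Besau and Werner [**7**] proved it for $n\ge3$ under containment conditions.

The classical isoperimetric inequality on the sphere is the model case of the Lévy-Gromov comparison theorem [**13**, Appendix C]. The floating area makes sense in any Riemannian manifold, so one may ask for a comparison theorem of the same kind. Are caps extremal among all convex bodies whose curvature is at least that of the sphere? Does (1.1) hold whenever the curvature is non-negative? In variable curvature there is no gnomonic projection, no polar body and no Steiner symmetrization, and an argument must still be sharp for every ellipsoid. We know of no earlier result of this kind.

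The question is tied to a problem of X. Wang [**20**]. He conjectured that a compact $n$-manifold with $\operatorname{Ric}\ge0$, whose boundary has principal curvatures at least $1$, has boundary area at most $\omega_{n-1}=n\kappa_n$. This would follow from (1.1) under $\operatorname{Ric}\ge0$, see Section 7. It holds for $n\le3$ and for non-negative sectional curvature [**20**]. To our knowledge it has remained open for $n\ge4$.

We answer both questions for surfaces, and the second one in every dimension for products of surfaces and Euclidean spaces. For arbitrary metrics with $\operatorname{Ric}\ge0$ in dimensions three and four, we prove sharp inequalities that in Euclidean space are differential forms of (1.1). They yield Wang's conjecture for $n=4$, with a lower bound on the Gauss-Kronecker curvature in place of the bound on all principal curvatures. We do not prove (1.1) itself for general metrics when $n\ge3$.

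Our main tool is a divergence inequality for distance functions restricted to the boundary, in which only the Ricci curvature appears. We combine it with several known ideas. On surfaces we use Alexandrov's development of a curve (see [**16**]) and the center of F. Gao, D. Hug and R. Schneider [**12**]. For products we use Schwarz symmetrization and an inequality of A. Kolesnikov and E. Milman [**15**]. In higher dimensions we integrate over chords. This method, with an estimate that is sharp in just one dimension, is modelled on C. Croke's isoperimetric inequality [**11**], see also [**14**].

Section 2 states the results and Section 3 contains the divergence inequality. Surfaces, products and Ricci bounds are treated in Sections 4, 5 and 6. Section 7 describes what remains open.

## 2. Statement of the Main Theorems

Unless stated otherwise, a *convex body* is a compact, connected, smooth Riemannian manifold $K$ of dimension $n\ge2$ whose boundary $\operatorname{bd}K$ is non-empty and has positive definite shape operator $S$. The outer unit normal is $N$, and $S$ is the identity for the Euclidean unit ball. We write $H_{n-1}=\det S$, and $P(K)$ is the area of $\operatorname{bd}K$. The symbols $\nabla$ and $\operatorname{div}$ refer to $\operatorname{bd}K$ unless we say otherwise.

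**Definition** (Floating Area)**.** *The floating area of a convex body $K$ is*

$$\Omega(K)=\int_{\operatorname{bd}K}H_{n-1}^{\frac1{n+1}}\,dp .$$

**Theorem 2.1.** *Let $K$ be a two-dimensional convex body of area $A$ and Gauss curvature at least $\lambda\ge0$. Then $\lambda A<2\pi$ and*

$$\Omega(K)^3\le A\,(2\pi-\lambda A)(4\pi-\lambda A)=\Omega(C^K)^3,\tag{2.1}$$

*where $C^K$ is a geodesic disc of area $A$ in the simply connected surface of constant curvature $\lambda$. For $\lambda>0$ equality holds if and only if $K$ is isometric to $C^K$. For $\lambda=0$ it holds if and only if $K$ is isometric to a Euclidean ellipse.*

By a convex body *in* a complete manifold $X$ we mean a domain in $X$ that is a convex body and contains a minimizing geodesic of $X$ between any two of its points.

**Theorem 2.2.** *Let $X=X_1\times\dots\times X_j\times\mathbb R^l$, where the $X_i$ are complete surfaces of non-negative curvature. Then (1.1) holds for every convex body in $X$.*

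For a smooth function $f$ on $\operatorname{bd}K$ we set

$$Q(f)=\int_{\operatorname{bd}K}\big(f^2\operatorname{tr}S-S^{-1}\nabla f\cdot\nabla f\big)\,dp .$$

**Theorem 2.3.** *Let $K$ be a convex body with $\operatorname{Ric}\ge0$, and let $f$ be a smooth positive function on $\operatorname{bd}K$.*

*(i) If $n=3$, then*

$$\frac{Q(f)}2\le\Big(\frac{4\pi}{3\operatorname{vol}_3(K)}\Big)^{\frac12}\int_{\operatorname{bd}K}f^2H_2^{-\frac14}\,dp .$$

*(ii) If $n\ge4$ and $\gamma_n=\frac{(n-2)^2}{4(n-3)}$, then*

$$\frac{Q(f)}{n-1}\le\gamma_n\bigg(\frac{\omega_{n-1}}{\int_{\operatorname{bd}K}f\,dp}\bigg)^{\frac2{n-1}}\int_{\operatorname{bd}K}f^{\frac{2n}{n-1}}H_{n-1}^{-\frac1{n-1}}\,dp .$$

*If equality holds in (i), or in (ii) with $n=4$, then $K$ is isometric to a Euclidean ellipsoid.*

Note that $\gamma_4=1$. Two choices of $f$ are of particular interest. The first is the density $f_K=H_{n-1}^{1/(n+1)}$ of the floating area.

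**Definition** (Total Affine Mean Curvature)**.** *The affine mean curvature of $\operatorname{bd}K$ is $\frac1{n-1}\big(f_K\operatorname{tr}S+\operatorname{div}(S^{-1}\nabla f_K)\big)$. Its integral against $f_K\,dp$ is the total affine mean curvature $\mathcal H(K)=\frac1{n-1}Q(f_K)$.*

In $\mathbb R^n$ these are the classical notions. An ellipsoid has constant affine mean curvature $(\kappa_n/\operatorname{vol}_n)^{2/(n+1)}=(\omega_{n-1}/\Omega)^{2/(n-1)}$. Thus Theorem 2.3 with $f=f_K$ gives the following

**Corollary 2.4.** *Let $K$ be a convex body with $\operatorname{Ric}\ge0$. Then*

$$\mathcal H(K)^2\operatorname{vol}_3(K)\le\frac{4\pi}3\,\Omega(K)^2\quad\text{or}\quad\mathcal H(K)\le0\qquad\text{if }n=3,$$

$$\mathcal H(K)\le(2\pi^2)^{\frac23}\,\Omega(K)^{\frac13}\qquad\text{if }n=4.$$

*In each dimension, the resulting positive upper bound for $\mathcal H(K)$ is attained exactly by Euclidean ellipsoids.*

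The second choice is $f=1$.

**Corollary 2.5.** *Let $K$ be a four-dimensional convex body with $\operatorname{Ric}\ge0$. Then*

$$P(K)^{\frac43}\le(2\pi^2)^{\frac13}\int_{\operatorname{bd}K}H_3^{-\frac13}\,dp,\tag{2.2}$$

*with equality if and only if $K$ is a Euclidean ball. In particular, if $H_3\ge1$, then $P(K)\le2\pi^2=\omega_3$, with equality only for the Euclidean unit ball.*

The integral in (2.2) is the $L_{-1}$-floating area in the terminology of [**7**].

## 3. Distance Functions on a Convex Body

We put $m=n-1$ and assume $\operatorname{Ric}\ge m\lambda$ with $\lambda\in\{0,1\}$. Let $\operatorname{sn}t=t$ if $\lambda=0$ and $\operatorname{sn}t=\sin t$ if $\lambda=1$, and let $\operatorname{ct}=\operatorname{sn}'/\operatorname{sn}$. For the standard comparison theorems we refer to [**9**].

Since $S>0$, every shortest path in $K$ is a geodesic. It meets $\operatorname{bd}K$ at most at its endpoints, and does so transversally. We call it a *segment*. If a segment of length $r$ ends at $p\in\operatorname{bd}K$ with unit velocity $v$, we put $c=v\cdot N(p)$. Then

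$$c\ge c_0\,r\tag{3.1}$$

for a constant $c_0=c_0(K)>0$. Indeed, along nearly tangential geodesics close to the boundary, the distance to $\operatorname{bd}K$ has second derivative at most $-k_0<0$. So a geodesic that enters $K$ with small $c$ leaves it within time $2c/k_0$.

Fix $q\in K$ and let $r=d(q,\cdot)$. The restriction of $r$ to $\operatorname{bd}K\setminus\{q\}$ is locally semiconcave, hence twice differentiable almost everywhere. At a point of differentiability the tangential part of $v$ is $\nabla r$. Thus the segment from $q$ is unique there, and

$$c=\sqrt{1-|\nabla r|^2},\qquad v=c\,(N+z),\qquad\text{where } z:=\frac{\nabla r}{c}.\tag{3.2}$$

We also use polar coordinates at a point of $K$. For a unit vector $\theta$, pointing inwards if the point lies on the boundary, let $\tau(\theta)$ be the length of the longest segment with initial direction $\theta$. Let $J(t,\theta)$ be the volume density, so that the volume element is $J\,dt\,d\theta$ for $t<\tau(\theta)$. By Bishop's theorem, $J/\operatorname{sn}^m$ is non-increasing on $(0,\tau(\theta)]$, with limit $1$ at $0$. If it equals $1$ at time $t$, then all radial sectional curvatures up to time $t$ equal $\lambda$.

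Let $E$ be the closed set of directions whose longest segment ends on $\operatorname{bd}K$, and let $c'$ be the value of $c$ at that endpoint. By the area formula,

$$c'\cdot(\text{area element of }\operatorname{bd}K)=J(\tau(\theta),\theta)\,d\theta\qquad\text{on }E.\tag{3.3}$$

**Lemma 3.1.** *For every $q\in K$ we have, in the sense of distributions on $\operatorname{bd}K\setminus\{q\}$,*

$$\operatorname{div}z\le\frac{m\operatorname{ct}r}{c}-\operatorname{tr}S-Sz\cdot z .\tag{3.4}$$

*Proof.* Suppose first that $r$ is any smooth function near a boundary point, with unit gradient $v$ in $K$ and $c=v\cdot N>0$. Let $D^2r$ and $\Delta r$ be its Hessian and Laplacian in $K$. The tangential divergence of the identity $N+z=v/c$ reads

$$\operatorname{tr}S+\operatorname{div}z=\frac{\Delta r-D^2r(N,N)-z\cdot\nabla c}{c}.$$

We have $z\cdot\nabla c=D^2r(z,N)+c\,Sz\cdot z$. Since $D^2r(v,\cdot)=0$, also $D^2r(z,N)=-D^2r(N,N)$. The two Hessian terms cancel, and

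$$\operatorname{div}z=\frac{\Delta r}{c}-\operatorname{tr}S-Sz\cdot z .\tag{3.5}$$

Now let $r=d(q,\cdot)$, and let $p$ be a point where $r|_{\operatorname{bd}K}$ is twice differentiable. Let $q'$ be the point at distance $\varepsilon$ from $q$ on the segment to $p$. Then $p$ is not conjugate to $q'$, so the lengths of nearby geodesics from $q'$ define a smooth function $\tilde r$ near $p$. It has unit gradient, $r\le\varepsilon+\tilde r$ with equality at $p$, and $\Delta\tilde r(p)\le m\operatorname{ct}(r(p)-\varepsilon)$.

The operator $u\mapsto\operatorname{div}\big(\nabla u/\sqrt{1-|\nabla u|^2}\big)$ is elliptic. Applying (3.5) to $\tilde r$ and letting $\varepsilon\to0$, we obtain (3.4) at $p$, with the pointwise divergence on the left.

Finally, mollify $r$ in a chart of $\operatorname{bd}K\setminus\{q\}$, and let $z_\varepsilon$ be the corresponding fields. By (3.1) they are locally uniformly bounded. By semiconcavity, $\operatorname{div}z_\varepsilon$ is locally uniformly bounded from above. Both converge almost everywhere, to $z$ and to its pointwise divergence. Fatou's lemma gives (3.4) in the sense of distributions. q.e.d.

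## 4. Surfaces

By scaling we may assume $\lambda\in\{0,1\}$. Put $y(r)=\int_0^r\operatorname{sn}t\,dt$.

We begin with the model surfaces, where we need non-smooth bodies and use generalized curvature as in [**5**]. Let $L$ be a compact convex set in $\mathbb R^2$ or $\mathbb S^2$ with an interior point $u$. In the spherical case assume that $L$ lies in the open hemisphere centered at $u$. Let $\bar L$ be $L-u$, or the gnomonic projection of $L$ at $u$. If $r(\theta)$ is the radial function of $L$, then $G=\operatorname{ct}r$ is the support function of the polar of $\bar L$. Every positive $2\pi$-periodic function with $G''+G\ge0$ arises in this way.

The affine arc length element of $\bar L$ is $(G''+G)^{1/3}G^{-1}d\theta$, with $G''$ taken almost everywhere. In the spherical case the floating measure carries the additional factor $\cos r$, see the proof of [**5**, Theorem 7.7]. Hence

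$$\Omega(L)=\int_0^{2\pi}(G''+G)^{\frac13}\operatorname{sn}r\,d\theta,\qquad\operatorname{vol}_2(L)=\int_0^{2\pi}y(r)\,d\theta.\tag{4.1}$$

**Lemma 4.1.** *Inequality (2.1) holds for $L$, with equality exactly for ellipses if $\lambda=0$ and for caps if $\lambda=1$.*

*Proof.* For $\lambda=0$ this is (1.1). Let $\lambda=1$. By [**12**] (see also [**7**, Theorem 2.1]) we may choose $u$ so that $\bar L$ has its centroid at the origin. The Blaschke-Santaló inequality gives $\int G(G''+G)\cdot\int G^{-2}\le4\pi^2$. By Hölder's inequality,

$$\Omega(L)^3\le\int G(G''+G)\cdot\int G^{-2}\cdot\int G\sin^3r\le4\pi^2\int_0^{2\pi}\sin^2r\cos r\,d\theta .$$

The last integrand equals $y(1-y)(2-y)$, which is strictly concave in $y\in[0,1]$. Jensen's inequality gives (2.1). Equality forces $r$ to be constant, and caps do give equality. q.e.d.

*Proof of Theorem 2.1.* Let $k>0$ be the geodesic curvature of $\operatorname{bd}K$. By the Gauss-Bonnet theorem, $K$ is a disc and $\lambda A<2\pi$.

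*Step 1: Choice of a center.* If $\lambda=0$, let $o$ be any interior point. If $\lambda=1$, let $\delta$ be the distance to $\operatorname{bd}K$, let $o$ be a maximum point of $\delta$, and define $\varepsilon\in(0,\frac\pi2)$ by $\tan\varepsilon=\min k$.

Along an inner normal, the curvature of the parallel curves satisfies $k'\ge k^2+1$, so it is at least $\tan(\delta+\varepsilon)$. Hence $\delta+\varepsilon\le\frac\pi2$. As in [**10**, Theorem 1.10], it follows that $u=\sin(\delta+\varepsilon)$ satisfies $u''+u\le0$ in the barrier sense along unit speed geodesics. Since $u$ is maximal at $o$, we get $u(t)\le u(o)\cos t$ for $t\le\frac\pi2$ along any segment from $o$. But $u\ge\sin\varepsilon>0$. So all segments from $o$ are shorter than $\frac\pi2$.

*Step 2: Development of the boundary.* Let $r=d(o,\cdot)$ and let $s$ be arc length on $\operatorname{bd}K$. Introduce the parameter $\vartheta$ by

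$$d\vartheta=\frac{c}{\operatorname{sn}r}\,ds,$$

and let $2\pi a$ be its total increment. By (3.1) this change of parameter is bi-Lipschitz.

Regard $g=\operatorname{ct}r>0$ as a $2\pi a$-periodic function of $\vartheta$. Then $g'=-z/\operatorname{sn}r$, where $z=c^{-1}dr/ds$. Since $1+z^2=c^{-2}$, Lemma 3.1 says that $dz/ds\le g/c-k/c^2$. Therefore

$$\frac{dg'}{ds}\ge\frac1{\operatorname{sn}r}\Big(\frac k{c^2}-\frac gc+\frac{g\,(1-c^2)}c\Big)=\Big(\frac k{c^3}-g\Big)\frac{d\vartheta}{ds}.$$

Thus $g''+g\ge k/c^3$ as measures, and

$$\Omega(K)=\int_0^{2\pi a}\frac{k^{\frac13}}c\operatorname{sn}r\,d\vartheta\le\int_0^{2\pi a}(g''+g)^{\frac13}\operatorname{sn}r\,d\vartheta .\tag{4.2}$$

*Step 3: Area estimates.* Use polar coordinates at $o$. Put $j(\theta)=J(\tau,\theta)/\operatorname{sn}\tau\le1$ for $\theta\in E$, and $j(\theta)=0$ otherwise. By (3.3), $d\vartheta=j\,d\theta$, so $a\le1$. By Bishop's theorem, for every $\theta$,

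$$j\,y(\tau)\le\int_0^{\tau}J\,dt\le y(\tau).\tag{4.3}$$

For $\lambda=1$, the right inequality and Step 1 give $1-\int_0^\tau J\,dt\ge\cos\tau\ge j\cos\tau$. Integrating in $\theta$, we obtain

$$\int y(r)\,d\vartheta\le A,\qquad\text{and}\qquad\int\cos r\,d\vartheta\le2\pi-A\quad\text{if }\lambda=1.\tag{4.4}$$

*Step 4: Closing up the development.* The function $G(\theta)=g(a\theta)$ is positive and $2\pi$-periodic. Since $a\le1$,

$$(G''+G)(\theta)\ge a^2(g''+g)(a\theta)\ge0 .$$

So $G$ defines a convex set $L$ in the model surface. Let $\hat A$ be its area. By (4.1), (4.2) and (4.4),

$$\Omega(K)^3\le a\,\Omega(L)^3,\qquad a\hat A\le A,\qquad a(2\pi-\lambda\hat A)\le2\pi-\lambda A .$$

For $\lambda=0$, Lemma 4.1 now gives (2.1). For $\lambda=1$, put $\Psi(x,w)=w-w^3/(x+w)^2$ for $x,w>0$. The right side of (2.1) equals $4\pi^2\Psi(A,2\pi-A)$. The function $\Psi$ is homogeneous of degree one and strictly increasing in $x$. It is also increasing in $w$, because $\partial_w\Psi=(1-b)^2(1+2b)$ with $b=w/(x+w)$. By Lemma 4.1,

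$$\Omega(K)^3\le4\pi^2\,\Psi\big(a\hat A,\,a(2\pi-\hat A)\big)\le4\pi^2\,\Psi(A,2\pi-A).$$

*Step 5: Equality.* Equality in (2.1) forces $a\hat A=A$, so the left inequality in (4.3) is an equality for almost all $\theta$. Hence the closed set $E$ contains all directions, and $J=\operatorname{sn}$. The exponential map at $o$ then yields a local isometry from a star-shaped domain of the model surface onto $K$, which maps boundary to boundary. It is a covering of a disc, hence an isometry. The domain has strictly convex boundary, so Lemma 4.1 applies to it and identifies $K$. The converse is contained in Lemma 4.1. q.e.d.

## 5. Products

We need the following result.

**Theorem 5.1** ([**15**])**.** *If $K$ is an $n$-dimensional convex body with $\operatorname{Ric}\ge0$, then every smooth function $\varphi$ on $\operatorname{bd}K$ satisfies*

$$Q(\varphi)\le\frac{n-1}{n\operatorname{vol}_n(K)}\Big(\int_{\operatorname{bd}K}\varphi\,dp\Big)^2 .$$

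**Proposition 5.2.** *Let $X_1$ be a complete surface of non-negative curvature, and let $Y$ be a complete manifold of dimension $n-2\ge1$. For every convex body $K$ in $X_1\times Y$ there is a convex body $K^*$ in $\mathbb R^2\times Y$ with $\operatorname{vol}_n(K^*)=\operatorname{vol}_n(K)$ and $\Omega(K^*)\ge\Omega(K)$.*

*Proof.* Let $D$ be the projection of $K$ to $Y$. For $y\in D$, the slice $K_y\subset X_1$ is connected, because a minimizing geodesic between two of its points stays in $X_1\times\{y\}$. If this surface is tangent to $\operatorname{bd}K$ somewhere, then $K_y$ is a single point, by strict convexity, and $y\in\operatorname{bd}D$. Otherwise $K_y$ is a convex body and $y\in\operatorname{int}D$. Write its area as $V(y)=\pi R(y)^2$, and put

$$K^*=\{(x,y)\in\mathbb R^2\times D:|x|\le R(y)\}.$$

The volumes agree by Fubini's theorem.

Let $y\in\operatorname{int}D$, and let $\nu$, $k$ and $s$ be the outer normal, the curvature and the arc length of $\operatorname{bd}K_y$. For $e\in T_yY$, let $\varphi_e$ be the normal velocity of the curves $\operatorname{bd}K_y$ as $y$ moves with velocity $e$. The tangent space of $\operatorname{bd}K$ is spanned by $\partial_s$ and the vectors $\tilde e=(\varphi_e\nu,e)$.

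Let $\beta=1/(N\cdot\nu)$, and let $b$ be $\beta$ times the second fundamental form of $\operatorname{bd}K$. If $e$ runs through an orthonormal basis, then the basis $\partial_s,\tilde e$ has Gram determinant $\beta^2$. In this basis $\det b=\beta^{n+1}H_{n-1}$, and so

$$H_{n-1}^{\frac1{n+1}}\,dp=(\det b)^{\frac1{n+1}}\,ds\,dy .$$

Move $y$ along the geodesic with initial velocity $e$, and let a dot denote the derivative along the normal trajectories of the curves. Then

$$b(\partial_s,\partial_s)=k,\qquad b(\partial_s,\tilde e)=-\partial_s\varphi_e,\qquad b(\tilde e,\tilde e)=-\dot\varphi_e .$$

Thus $\det b=k\det B$, where the Schur complement $B(e,e)=-\dot\varphi_e-(\partial_s\varphi_e)^2/k$ is a positive definite form on $T_yY$. We have $\dot V=\int\varphi_e\,ds$ and $\ddot V=\int(\dot\varphi_e+k\varphi_e^2)\,ds$. Theorem 5.1 for $K_y$ gives

$$\int B(e,e)\,ds=-\ddot V+Q(\varphi_e)\le-\ddot V+\frac{\dot V^2}{2V}=-2\pi R\;D^2R(e,e),\tag{5.1}$$

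where $D^2R$ is the Hessian in $Y$. In particular $D^2R<0$.

By Hölder's inequality, the concavity of $\det^{1/(n-2)}$, Theorem 2.1 with $\lambda=0$, and (5.1),

$$\int(k\det B)^{\frac1{n+1}}ds\le\Omega(K_y)^{\frac3{n+1}}\det\Big(\int B\,ds\Big)^{\frac1{n+1}}\le2\pi R^{\frac n{n+1}}\det(-D^2R)^{\frac1{n+1}} .$$

The right side is the value of the left side for $K^*$. The points over $\operatorname{bd}D$ form null sets in both boundaries, so integration over $D$ gives $\Omega(K)\le\Omega(K^*)$.

It remains to check that $K^*$ is a convex body. Over $\operatorname{int}D$ its boundary is smooth and strictly convex, since $D^2R<0$. Near a point over $\operatorname{bd}D$, the Morse lemma with parameters writes a defining function of $K$ as $|\xi|^2-u(y)$, with fiber coordinates $\xi$ and $du\neq0$. It follows that $V$ is $u$ times a smooth positive function. On the tangent space of $\operatorname{bd}D$, the form $-D^2u$ is a positive multiple of a Schur complement of the second fundamental form of $K$, so it is positive definite. Thus $K^*=\{\pi|x|^2\le V(y)\}$ is smooth and strictly convex there as well.

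Finally, any two points of $D$ are joined by a minimizing geodesic of $Y$ that lies in $D$, and $R$ is concave along it. So $K^*$ contains a minimizing geodesic between any two of its points. q.e.d.

*Proof of Theorem 2.2.* If $X$ is a single surface, use Theorem 2.1. Otherwise, apply Proposition 5.2 to each factor $X_i$ in turn. We arrive at a convex body in $\mathbb R^n$ with the same volume and at least the same floating area, and (1.1) applies to it. q.e.d.

## 6. Non-negative Ricci Curvature

Let $\operatorname{Ric}\ge0$ and fix a smooth function $f>0$ on $\operatorname{bd}K$. Put

$$d\mu=f\,dp,\qquad|\mu|=\mu(\operatorname{bd}K),\qquad\chi=\Big(\frac{f^{n+1}}{H_{n-1}}\Big)^{\frac12},\qquad z_0=\frac{S^{-1}\nabla f}{f}.$$

Suppose that $q\in K$ is joined to $p\in\operatorname{bd}K$ by a unique segment, which holds for almost all pairs considered below. With $r$, $c$, $z$ as in (3.2), evaluated at $p$, define

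$$\rho(p,q)=\frac{r\,c}{f(p)},\qquad t(p,q)=f(p)\;S(z-z_0)\cdot(z-z_0).$$

By (3.1), both $1/\rho$ and $t$ are $O(r^{-2})$. This justifies all uses of Fubini's theorem below.

We prove two inequalities for these functions. In the first $q$ is fixed, and in the second $p$ is fixed.

**Lemma 6.1.** *Let $q\in\operatorname{int}K$, or let $q\in\operatorname{bd}K$ and $n\ge4$. Then*

$$Q(f)\le\int_{\operatorname{bd}K}\Big(\frac m{\rho(p,q)}-t(p,q)\Big)\,d\mu(p).$$

*Proof.* Testing (3.4) with $f^2$ gives

$$\int\big(f^2\operatorname{tr}S+f^2\,Sz\cdot z-2f\,\nabla f\cdot z\big)\,dp\le m\int\frac{f^2}{rc}\,dp .$$

If $q\in\operatorname{bd}K$, we first cut off the test function at distance $\varepsilon$ from $q$. Since $|z|=O(1/r)$, the error is $O(\varepsilon^{m-2})$, which tends to zero. The claim follows from

$$f\,t=f^2\,Sz\cdot z-2f\,\nabla f\cdot z+S^{-1}\nabla f\cdot\nabla f .$$

q.e.d.

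**Lemma 6.2.** *For $p\in\operatorname{bd}K$ and non-negative Borel functions $\Phi$ and $F$,*

$$\int_K\Phi\big(t(p,q),\rho(p,q)\big)\,dq\le\chi(p)\int_0^\infty\!\!\int_{\mathbb R^m}\Phi(|w|^2,\rho)\,\rho^m\,dw\,d\rho,\tag{6.1}$$

$$\int_{\operatorname{bd}K}F\big(t(p,q)\big)\,\frac{\rho(q,p)}{\rho(p,q)^n}\,d\mu(q)\le\chi(p)\int_{\mathbb R^m}F(|w|^2)\,dw .\tag{6.2}$$

*Proof.* The segment from $p$ to $q$ has initial direction $\theta=-c(N+z)$, with $c=(1+|z|^2)^{-1/2}$. This parametrizes the inner hemisphere by $z\in T_p\operatorname{bd}K$, and $d\theta=c^n\,dz$. Substitute $w=(fS)^{1/2}(z-z_0)$. Then $t=|w|^2$ and $f^n\,dz=\chi\,dw$.

By Bishop's inequality $J\le r^m$,

$$dq\le r^m\,dr\,d\theta=\chi\,\rho^m\,d\rho\,dw,$$

which gives (6.1). For $q\in\operatorname{bd}K$, (3.3) gives

$$\rho(q,p)\,d\mu(q)=r\,c'\,dq\le r^n\,d\theta=\chi\,\rho(p,q)^n\,dw,$$

which gives (6.2). q.e.d.

For the equality cases we note that a flat convex body is isometric to a convex body in $\mathbb R^n$. Its universal cover develops isometrically onto a closed convex set. This set contains no line, by strict convexity, and it admits a cocompact group of isometries, so it is compact. The deck group then fixes the centroid and is trivial.

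*Proof of Theorem 2.3 (i).* Here $m=2$. Put $V=\operatorname{vol}_3(K)$, fix $p$, and let $b>0$. We have

$$\int_0^\infty\!\!\int_{\mathbb R^2}\Big(\frac2\rho-b-|w|^2\Big)_+\rho^2\,dw\,d\rho=\frac\pi2\int_0^{2/b}(2-b\rho)^2\,d\rho=\frac{4\pi}{3b}.$$

By (6.1),

$$\int_K\Big(\frac2\rho-t\Big)dq\le bV+\int_K\Big(\frac2\rho-b-t\Big)_+dq\le bV+\frac{4\pi\chi(p)}{3b}.\tag{6.3}$$

Choose $b=\big(4\pi\chi(p)/3V\big)^{1/2}$, so that the right side is $2bV$. Averaging Lemma 6.1 over $q\in K$ gives

$$Q(f)\le2\Big(\frac{4\pi}{3V}\Big)^{\frac12}\int\chi^{\frac12}\,d\mu .$$

This is (i), since $\chi^{1/2}f=f^2H_2^{-1/4}$.

If equality holds, then both inequalities in (6.3) are equalities for some $p$. In the linear coordinates $(\rho,\rho w)$ on $T_pK$, the set $\mathcal E=\{\rho>0,\ 2/\rho>b+|w|^2\}$ is an open ellipsoid. Almost every vector in $\mathcal E$ generates a segment with $J=r^2$, and these segments reach almost every point of $K$. So $\exp_p$ is a local isometry on $\mathcal E$ with dense image. Hence $K$ is flat. It is then a Euclidean convex body, and it coincides with the closure of $\mathcal E$. q.e.d.

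*Proof of Theorem 2.3 (ii).* Here $m\ge3$. Let $\bar\mu=\mu/|\mu|$, and put

$$\sigma(p,q)=\frac{\rho(q,p)}{\rho(p,q)^n},\qquad Z(p)=\int\sigma(p,q)^{\frac1m}\,d\bar\mu(q),\qquad T(p)=\int t(p,q)\,d\bar\mu(q).$$

For $\alpha,\beta,\varepsilon>0$,

$$\frac{\alpha^{1+\varepsilon}}{\beta^\varepsilon}+\frac{\beta^{1+\varepsilon}}{\alpha^\varepsilon}-\alpha-\beta=\frac{(\alpha^\varepsilon-\beta^\varepsilon)(\alpha^{1+\varepsilon}-\beta^{1+\varepsilon})}{(\alpha\beta)^\varepsilon}\ge0 .$$

With $\alpha=1/\rho(p,q)$, $\beta=1/\rho(q,p)$ and $\varepsilon=1/m$, this says that

$$\frac1{\rho(p,q)}+\frac1{\rho(q,p)}\le\sigma(p,q)^{\frac1m}+\sigma(q,p)^{\frac1m},\tag{6.4}$$

with equality only if $\rho(p,q)=\rho(q,p)$. Average Lemma 6.1 over $q$ with respect to $\bar\mu$, and use (6.4) and the symmetry of $\mu\otimes\mu$. We obtain

$$Q(f)\le\int(mZ-T)\,d\mu .\tag{6.5}$$

Now fix $p$. For $b>0$, a beta integral gives

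$$\int_{\mathbb R^m}(b+|w|^2)^{1-m}\,dw=2^{1-m}\,\frac{m-1}{m-2}\;\omega_m\,b^{1-\frac m2}.$$

By Hölder's inequality, and (6.2) with $F(t)=(b+t)^{1-m}$,

$$Z^m\le(b+T)^{m-1}\int\frac{\sigma\,d\bar\mu(q)}{(b+t)^{m-1}}\le\Big(\frac{b+T}2\Big)^{m-1}\,\frac{m-1}{m-2}\;b^{1-\frac m2}\,\frac{\omega_m\chi}{|\mu|}.\tag{6.6}$$

Choose $b=\frac{m-2}mT$, and write $\Lambda=(\omega_m\chi/|\mu|)^{2/m}$. Then (6.6) becomes

$$Z^2\le\frac{(m-1)^2}{m(m-2)}\,\Lambda T=\frac{4\gamma_n}m\,\Lambda T .$$

Hence $mZ\le2\sqrt{m\gamma_n\Lambda T}\le m\gamma_n\Lambda+T$. By (6.5), $Q(f)\le m\gamma_n\int\Lambda\,d\mu$. This is (ii), since $\chi^{2/m}f=f^{2n/m}H_{n-1}^{-1/m}$.

Suppose that $n=4$ and equality holds. Then (6.2) is an equality for some $p$ and a strictly positive $F$. So every inward geodesic from $p$ is a segment until it meets the boundary, and $J=r^m$ along it. Thus $K$ is flat, and we may regard it as a convex body in $\mathbb R^4$.

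Equality also holds in (6.4), so $\rho$ is symmetric. With $W=N/f$ we have $\rho(p,q)=W(p)\cdot(p-q)$, and therefore

$$\big(W(p)+W(q)\big)\cdot(p-q)=0\qquad\text{for all }p,q\in\operatorname{bd}K .$$

Fix affinely independent boundary points $q_0,\dots,q_4$. Subtracting the equation for $q_0$ from the one for $q_i$ shows that $W(p)\cdot(q_0-q_i)$ is an affine function of $p$. So $W$ is the restriction of an affine map. The polynomial $x\mapsto(W(x)+W(q_0))\cdot(x-q_0)$ has degree at most two and vanishes on $\operatorname{bd}K$. Its gradient at $q_0$ is $2W(q_0)\neq0$. Hence $\operatorname{bd}K$ lies in a quadric, and $K$ is an ellipsoid. q.e.d.

*Proof of Corollary 2.5.* Let $I=\int H_3^{-1/3}\,dp$. The arithmetic-geometric mean inequality, the Cauchy-Schwarz inequality, and Theorem 2.3 (ii) with $f=1$ give

$$\frac{P(K)^2}{I}\le\int H_3^{\frac13}\,dp\le\frac{Q(1)}3\le\Big(\frac{2\pi^2}{P(K)}\Big)^{\frac23}I .$$

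This is (2.2). Equality forces $K$ to be an ellipsoid with umbilic boundary, that is, a ball, and balls give equality. If $H_3\ge1$, then $I\le P(K)$, and the last assertion follows. q.e.d.

For $n\ge5$ and $H_{n-1}\ge1$, the same argument gives $P(K)\le\gamma_n^{(n-1)/2}\,\omega_{n-1}$. For $n=5$ this exceeds Wang's conjectured bound by the factor $81/64$.

## 7. The Isoperimetric Problem

Corollary 2.4 is a differential form of the affine isoperimetric inequality. In $\mathbb R^n$, let a convex body move inwards with normal speed $f_K$. By the work of B. Andrews [**1**] it shrinks to a point, and along the flow

$$\frac{d}{dt}\operatorname{vol}_n=-\Omega,\qquad\frac d{dt}\Omega=-\frac{n(n-1)}{n+1}\,\mathcal H .$$

Corollary 2.4 then bounds $d\Omega/d\operatorname{vol}_n$, and integrating this bound gives exactly (1.1) for $n=3$ and $n=4$. In a curved manifold, the derivative of $\Omega$ contains a further term involving the curvature tensor. We have not been able to control it, and so the following question remains open for $n\ge3$.

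**Question 7.1.** Let $K$ be a convex body with $\operatorname{Ric}\ge(n-1)\lambda\ge0$. Is $\Omega(K)\le\Omega(C^K)$, where $C^K$ is a geodesic ball of the same volume in the space form of curvature $\lambda$?

For spherical convex bodies this is Conjecture 7.5 of [**5**]. Theorem 2.1 gives a positive answer for $n=2$, and Theorem 2.2 gives one for $\lambda=0$ in products of surfaces and Euclidean spaces.

A positive answer for $\lambda=0$ would prove Wang's conjecture in all dimensions. Indeed, if $H_{n-1}\ge1$, then $P(K)\le\Omega(K)$. The Heintze-Karcher inequality in the form of A. Ros [**17**] gives

$$n\operatorname{vol}_n(K)\le\int_{\operatorname{bd}K}\frac{n-1}{\operatorname{tr}S}\,dp\le P(K).$$

Together with (1.1), these yield $P(K)\le\omega_{n-1}$. Corollary 2.5 establishes this consequence in dimension four.
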